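\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[font=small,labelfont=bf]{caption}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ord}{ord}

\title{Efficient List-Decoding and List-Recovery of Reed--Solomon Codes\\
at All Rates via Frobenius Conjugates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper constructs Reed--Solomon (RS) codes that can be efficiently
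list-decoded and list-recovered far beyond the Johnson bound, even when the
rate tends to zero or the input lists are polynomially large. The codes are
plain RS codes: they are not folded, and no subcode is taken. For length $n$,
dimension $k$ and input list size $\ell$, the Guruswami--Sudan algorithm needs
$\sqrt{kn\ell}$ agreements. The recent capacity-achieving decoders improve on
this by a constant factor when they run in polynomial time.

For every $\delta>0$ we give explicit RS codes over fields of polynomial size
that are list-recoverable in polynomial time from $kn^{\delta}$ agreements, for
every $k$ and every polynomially bounded $\ell$. We also give RS codes, in
every characteristic, that are list-recoverable from $(2+\eps)k$ agreements in
time $n^{\poly(\log(n\ell/k),\,1/\eps)}$. In particular, rate $\eps/3$ suffices
for list-recovery from radius $1-\eps$ in quasi-polynomial time, for input
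lists of any polynomial size.

The evaluation points are chosen so that the Frobenius map moves them along a
curve of low degree. The conjugates of one received symbol then serve as the
extra symbols of a Parvaresh--Vardy code, at no cost in rate.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\F$ be a finite field and let $E\subseteq\F$ be a set of $n$ evaluation
points. The \emph{Reed--Solomon (RS) code} of dimension $k$ on $E$ consists of
the vectors $(f(x))_{x\in E}$, where $f\in\F[X]$ has degree less than $k$. Its
rate is $R=k/n$.

We study the following decoding problem. The input is a set of pairs
$\cP\subseteq E\times\F$ and a threshold $A$. The task is to list every $f$ of
degree less than $k$ whose \emph{agreement}
\[
\agr(f,\cP)=|\{x\in E:(x,f(x))\in\cP\}|
\]
is at least $A$. If $\cP$ has one pair above each $x$, this is
\emph{list-decoding}. If it has at most $\ell$, this is \emph{list-recovery}
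with input list size $\ell$. Agreement $\eps n$ corresponds to radius $1-\eps$.
We write $N$ for an upper bound on $|\cP|$, so that usually $N=n\ell$. The
meaningful range is $A\ge k$, because any $k$ values can be interpolated.

\paragraph{List-decoding of RS codes.}
Guruswami and Sudan \cite{GS99} solve the problem in polynomial time when
$A>\sqrt{kN}$, which is the Johnson bound. This threshold was recently passed
by Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26}, who decode RS
codes of \emph{constant} rate up to capacity in large characteristic. Their
algorithm solves a differential equation of some order $d$ in time
$|\F|^{O(d)}$, and its analysis needs $d$ to be at least a constant multiple of
$kn/A^2$ (see \cite{HKS26}). In polynomial time it therefore gains a constant
factor over $\sqrt{kn}$. At constant rate that is all there is to gain. When
$k=n^{\gamma}$ with $0<\gamma<1$, however, a polynomial gap remains between the
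Johnson bound $n^{(1+\gamma)/2}$ and the limit $n^\gamma$.

\paragraph{List-recovery of RS codes.}
A similar gap appears at every rate once $\ell$ grows. At radius $1-\eps$ the
Guruswami--Sudan algorithm needs rate below $\eps^2/\ell$. Guo, Li, Shangguan,
Tamo and Wootters \cite{GLSTW} used tree packings to show that rate
$\Omega\big(\eps/(\sqrt{\ell}\,(\log(1/\eps)+1))\big)$ is possible, with output
list size $O(\ell/\eps)$, for random evaluation points in an exponentially
large field. They asked whether rate $\Omega(\eps)$ is possible independently
of $\ell$, and whether such codes can be decoded efficiently. The first
question now has a good combinatorial answer (see Section~\ref{sec:related}).
For growing $\ell$, we know of no efficient algorithm for any RS code over a
field of moderate size that improves on the exponent in $1/\ell$. Algorithms of
that kind were known for modified codes, such as Parvaresh--Vardy codes and
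folded RS codes \cite{PV05,GR08,GUV09}.

\paragraph{Motivating question.}
Can a plain RS code be decoded efficiently from agreement close to $k$ when the
ratio $N/k$ is large, for example a power of $n$? The answer has to depend on
the evaluation set. Full-length codes in small characteristic have
superpolynomial lists in this range, both for list-decoding \cite{BKR10} and
for list-recovery \cite{GR06}. We show that suitable evaluation sets make the
answer positive.

\subsection{Contributions}

\paragraph{Polynomial-time decoding at all rates.}
Our first construction is a cyclic RS code.

\begin{theorem}[RS codes on roots of unity]\label{thm:roots}
Let $D,s\ge2$ be integers such that $m=D^s-1$ exceeds an absolute constant. In
deterministic time $m^{O(1)}$ one can construct a field $\F$ of size
$m^{O(s)}$, containing a multiplicative subgroup $E$ of order $m$, with the
following property. For all integers $r\ge1$ and $N\ge k\ge1$, and every
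$\cP\subseteq E\times\F$ with $|\cP|\le N$, all polynomials $f$ of degree less
than $k$ with
\[
\agr(f,\cP)\ \ge\ 4D^{r-1}\,k\,(N/k)^{1/r}
\]
can be listed in deterministic time $m^{O(r)}N^{O(1)}$.
\end{theorem}

The running time also bounds the list size. The theorem applies to every subset
of $E$, since $\cP$ need not use all the points. Taking $D$ to be a small power
of $n$ gives the following.

\begin{corollary}[Fields of polynomial size]\label{cor:poly}
Fix $\delta\in(0,1]$ and $B\ge1$. For all large $n$, one can construct in
polynomial time a set of $n$ points in a field of size $n^{O(B/\delta^2)}$ such
that, for every $k$ and every $\ell\le n^{B-1}$, the RS code of dimension $k$
on this set can be list-recovered from $kn^{\delta}$ agreements in
deterministic time $n^{O(B/\delta)}$.
\end{corollary}

Thus for $k=n^\gamma$ the exponent $(1+\gamma)/2$ drops to $\gamma+\delta$,
which is optimal up to $\delta$. Taking $D=2$ gives a statement in the
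parameters of \cite{GLSTW}.

\begin{corollary}[Rate $\eps^{1+\delta}/\ell^{\delta}$]\label{cor:rate}
For all large $n$, one can construct in polynomial time a set of $n$ points in
a field of size $n^{O(\log n)}$ with the following property. For all
$\delta,\eps\in(0,1]$ and $\ell\ge1$, every RS code on this set of rate at most
$2^{-O(1/\delta)}\eps^{1+\delta}/\ell^{\delta}$ can be list-recovered from
radius $1-\eps$ in deterministic time $n^{O(1/\delta)}\ell^{O(1)}$.
\end{corollary}

\paragraph{Decoding within a factor of two of capacity.}
Our second construction removes the dependence of the threshold on $N$
altogether. It works in every characteristic.

\begin{theorem}[RS codes decodable from $(2+\eps)k$ agreements]\label{thm:main}
Let $q$ be a prime power, $\eps\in(0,1]$ and $\lambda\ge2$. Put
$r=\big\lceil\frac3\eps\lceil2\log\lambda\rceil\big\rceil$ and
$\F=\F_{q^{10r^3}}$. In deterministic time $q^{O(r^4)}$ one can construct a set
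$E\subseteq\F$ of $q-1$ points with the following property. For every $k<q$ and
every $\cP\subseteq E\times\F$ with $|\cP|\le\lambda k$, all polynomials $f$ of
degree less than $k$ with
\[
\agr(f,\cP)\ge(2+\eps)k
\]
can be listed in deterministic time $q^{O(r^4)}$.
\end{theorem}

\begin{corollary}[Rate $\eps/3$ for every input list size]\label{cor:const}
For all $\eps\in(0,1]$, $\ell\ge1$ and $n\ge3/\eps$, there is an RS code of
length $n$ and dimension $\lfloor\eps n/3\rfloor$, over a field of
characteristic two, that can be constructed and list-recovered from radius
$1-\eps$ in deterministic time $n^{O(\log^4(2\ell/\eps))}$.
\end{corollary}

This answers both questions of \cite{GLSTW} with a single code, in
quasi-polynomial time for all $\ell\le n^{O(1)}$. The exponent of the running
time is polylogarithmic in $\ell/\eps$. In the differential approach it is at
least linear in $1/\eps$, already for $\ell=1$.

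\paragraph{A linear-algebraic decoder.}
The same construction has a very simple decoder whose running time has an
absolute exponent.

\begin{theorem}\label{thm:linear}
Let $q$ be a prime power, $r\ge1$ and $\F=\F_{q^{10r^3}}$. For all but a $1/q$
fraction of $\theta\in\F$, the set $E=\{u+\theta/u:u\in\F_q^*\}$ has $q-1$
points and the following property. For every $k<q$ and every
$\cP\subseteq E\times\F$ with $|\cP|\le N$, at most $(r+1)^{r^3}$ polynomials
$f$ of degree less than $k$ satisfy
\[
\agr(f,\cP)\ge 2k+\frac{N}{r+1}.
\]
They lie in an affine $\F_q$-space of dimension less than $r^3$ that can be
computed in time $\poly(q,N,r)$, and they can be listed in randomized time
$(r+1)^{r^3}\poly(q,N,r)$. A suitable $\theta$ can be found in deterministic
time $q^{O(r^4)}$.
\end{theorem}

With $r=\lceil\ell/\eps\rceil$ this gives radius $1-2R-\eps$.

\paragraph{What is not achieved.}
Theorems~\ref{thm:main} and~\ref{thm:linear} stop a factor of two short of
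capacity, and they improve on the Johnson radius for list-decoding only when
$R<1/4$. Our list sizes are larger than the bound $O(\ell/\eps)$ of
\cite{GLSTW}. All of our results need an extension field and a special
evaluation set. Table~\ref{tab} compares them with earlier work.

\begin{table}[t]
\centering
\caption{Decoding RS codes of length $n$ and dimension $k$ with input list size
$\ell$. Here $\lambda=n\ell/k$, and $\delta,\eps>0$ are constants. The code of
Theorem~\ref{thm:main} is constructed within the stated decoding
time.}\label{tab}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|}
\hline
 & Points & Agreement & Field size & Decoding time\\
\hline\hline
\cite{GS99} & any & $k\sqrt\lambda$ & any & polynomial\\
\hline
\cite{GLSTW} & random & $O(k\sqrt\ell\log(2n/k))$ & exponential & no algorithm\\
\hline
\cite{BCPZZ26,HKS26}, $\ell=1$ & any & $(1+\eps)k$ & characteristic $>k$ &
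$|\F|^{O(d)}$, $d=\Omega(\lambda)$\\
\hline\hline
Cor.~\ref{cor:poly}, $\ell\le n^{O(1)}$ & explicit & $kn^\delta$ & $n^{O(1)}$ &
$n^{O(1)}$\\
\hline
Cor.~\ref{cor:rate} & explicit & $O(k\lambda^\delta)$ & $n^{O(\log n)}$ &
$(n\ell)^{O(1)}$\\
\hline
Thm.~\ref{thm:main} & constructed & $(2+\eps)k$ & $n^{O(\log^3\lambda)}$ &
$n^{O(\log^4\lambda)}$\\
\hline
\end{tabular}
\end{table}

\subsection{Related Work}\label{sec:related}

\paragraph{Random evaluation points.}
Random RS codes achieve list-decoding capacity \cite{BGM23}, even over fields
of linear size \cite{GZ23,AGL24}. They also achieve list-recovery capacity with
list size polynomial in $\ell$ \cite{LMS25,BCDZ25}. These results are
combinatorial.

\paragraph{Decoding at constant rate.}
The algorithm of \cite{BCPZZ26} was extended by Jeronimo \cite{Jer26}, who also
treats list-recovery with constant $\ell$. Alrabiah, Goyal and Guruswami
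\cite{AGG26a} showed that restrictions on the field and on the list size in
these results are necessary.

\paragraph{Explicit evaluation points.}
Chatterjee et al.\ \cite{CGGGRZ26} gave a deterministic construction beyond the
Johnson bound over very large fields. Alrabiah, Goyal and Guruswami
\cite{AGG26b} constructed capacity-achieving RS codes over extension fields by
arranging a subspace design property over a subfield. According to the account
in \cite{YZ26}, on which we rely, their extension degree is at least doubly
exponential in the inverse of the gap to capacity. Yuan and Zhu \cite{YZ26}
obtained such codes over prime fields of linear size. The works
\cite{AGG26b,YZ26} are the closest to ours in aim. They fix the rate and the
gap, and in that setting they achieve a better radius and a better list size
than we do. Our results concern the regime where $N/k$ grows.

\paragraph{Variants of RS codes.}
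We borrow several tools from this literature. Interpolation through several
correlated polynomials is due to Parvaresh and Vardy \cite{PV05}, and was
developed in \cite{GR08,GUV09}. Guruswami and Xing \cite{GX13} interpolated
through the Frobenius conjugates of the received word, for RS codes whose
evaluation points lie in a subfield. They then passed to a subcode, defined by
a subspace design, to make the list small. Theorem~\ref{thm:linear} can be
viewed as finding a plain RS code among such subcodes. Our root-finding builds
on the algorithms of Roth and Ruckenstein \cite{RR00} and Kopparty
\cite{Kop15}, and the last step of Theorem~\ref{thm:linear} is the pruning
argument of \cite{KRSW18}. The new ingredients are the two evaluation sets and
the analysis of the equations that they produce.

\subsection{Technical Overview}

\paragraph{One symbol is many symbols.}
Let $\F$ be an extension of $\F_q$. Write $f^{\sigma^i}$ for the polynomial
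obtained by raising each coefficient of $f$ to the power $q^i$. Then
\begin{equation}\label{eq:frob}
f(x)=y\quad\Longrightarrow\quad f^{\sigma^i}(x^{q^i})=y^{q^i}
\quad\text{for all } i\ge0 .
\end{equation}
So a single correct symbol gives correct values of $r$ polynomials at the $r$
points $x,x^q,\dots,x^{q^{r-1}}$. Suppose that, as $x$ runs over $E$, these
points are low-degree functions of a single parameter. Then the $r$ values are
evaluations of $r$ low-degree functions of that parameter. Interpolation in
$r+1$ variables replaces $\sqrt{N/k}$ by roughly $(N/k)^{1/r}$, and yields one
algebraic equation satisfied by every polynomial in the list.

The equation must have few solutions. The obvious choice $E\subseteq\F_q$ fails
this test, because the equation may be $f^\sigma=f$, which has $q^k$ solutions.
We use two choices in which the functions have degree greater than one.

\paragraph{Roots of unity.}
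If $q\equiv D\pmod m$, then $x^q=x^D$ on the $m$-th roots of unity. The
equation relates $f(X),f^\sigma(X^D),f^{\sigma^2}(X^{D^2}),\dots$, and we pay a
factor $D^{r-1}$ in the degree. We solve it by power series expansion at an
evaluation point. The $j$-th coefficient of $f$ is determined up to the kernel
of a linear map $L_j$. All these kernels embed, as different eigenspaces, in
the root space of a single linearized polynomial. Their dimensions therefore
add up to less than $r$.

\paragraph{A quadratic parametrization.}
If $x=u+\theta/u$ with $u\in\F_q^*$, then $x^{q^i}=u+\theta^{q^i}/u$. This has
degree two in $u$ for \emph{every} $i$, which is the source of the factor two.
Now the leading coefficient $c$ of a polynomial of degree $j$ appears twice: as
$c$ at $u=\infty$, and as $\theta^jc$ at $u=0$. When the equation is linear,
each end confines its copy to a small $\F_q$-subspace. For most $\theta$, any
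two such constraints are compatible for only a few values of $j$. When the
equation is nonlinear, we run the Roth--Ruckenstein recursion at both ends at
once. At each step, either a degree drops, which can happen only a few times,
or the linear analysis applies.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:roots} proves
Theorem~\ref{thm:roots} and its corollaries. Section~\ref{sec:quad} introduces
the second construction and proves Theorem~\ref{thm:linear}.
Section~\ref{sec:main} proves Theorem~\ref{thm:main}.
Sections~\ref{sec:quad} and~\ref{sec:main} do not depend on
Section~\ref{sec:roots}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two. Throughout, $\F$ is a finite extension of $\F_q$
and $r\ge1$ is an integer. For $z\in\F$ we write
\[
\bar z=(z,z^q,\dots,z^{q^{r-1}})\in\F^r .
\]
The map $z\mapsto\bar z$ is $\F_q$-linear. We let $Y=(Y_0,\dots,Y_{r-1})$ be a
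tuple of variables. For an exponent vector $a$, we write $Y^a$ for the
corresponding monomial and $|a|$ for its degree.

\begin{fact}\label{fact:lin}
If $a_0,\dots,a_{r-1}\in\F$ are not all zero, then the roots of
$\sum_i a_iZ^{q^i}$ in the algebraic closure of $\F$ form an $\F_q$-vector
space of dimension at most $r-1$.
\end{fact}

Indeed, the polynomial is nonzero, defines an $\F_q$-linear map, and has degree
at most $q^{r-1}$.

A polynomial has \emph{multiplicity at least $M$} at a point if its expansion
around that point has no term of total degree less than $M$.

\begin{fact}\label{fact:interp}
Multiplicity at least $M$ at a point of $\F^{r+1}$ imposes $\binom{M+r}{r+1}$
homogeneous linear conditions on a polynomial $Q(U,Y)$. If $Q$ has multiplicity
at least $M$ at $(u_0,v)$, and $\Phi$ is an $r$-tuple of rational functions of
$U$ that are regular at $u_0$ with $\Phi(u_0)=v$, then $Q(U,\Phi(U))$ vanishes
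to order at least $M$ at $u_0$.
\end{fact}

Each of our algorithms produces a set of candidates that contains the desired
list. It then discards the candidates whose agreement is too small.

\section{Polynomial-Time Decoding on Roots of Unity}\label{sec:roots}

\subsection{The Code}

Let $D,s\ge2$ and $m=D^s-1$. Note that $D\le m$, and that $D$ has
multiplicative order exactly $s$ modulo $m$.

We use the following form of Linnik's theorem \cite[Corollary~18.8]{IK04}.
There are absolute constants $c,L>0$ such that, for all large $m$, all $a$
coprime to $m$ and all $z\ge m^L$, the Chebyshev function satisfies
$\psi(z;m,a)\ge cz/(\varphi(m)\sqrt m)$.

\begin{lemma}\label{lem:prime}
There is an absolute constant $C$ such that, if $m$ is large, some prime $p$
with $m<p\le m^C$ satisfies $p\equiv D\pmod m$, and $D^s$ has multiplicative
order at least $m$ modulo $p$.
\end{lemma}

\begin{proof}
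Let $C=\max\{L,8\}$ and $z=m^C$. Proper prime powers contribute
$O(\sqrt z\log z)$ to $\psi(z;m,D)$. Hence, for large $m$, more than $m^4$
primes up to $z$ are congruent to $D$ modulo $m$. At most $m$ of them are at
most $m$. At most $m^3$ of them divide $\prod_{j=1}^{m-1}((m+1)^j-1)$, since
this product is less than $2^{m^3}$. Any other one has the required properties,
because $D^s=m+1$.
\end{proof}

We find such a $p$ by exhaustive search. In this section $q=p$ and
$\F=\F_{p^s}$. Since $p$ has order $s$ modulo $m$, every irreducible factor of
the $m$-th cyclotomic polynomial over $\F_p$ has degree $s$. Berlekamp's
algorithm finds one in deterministic time $\poly(p,m)$. This gives both $\F$
and a generator of its subgroup $E$ of order $m$.

For $f\in\F[X]$ define
\[
\Phi(f)=\big(f^{\sigma^i}(X^{D^i})\big)_{0\le i<r}\in\F[X]^r .
\]
Every $x\in E$ satisfies $x^{p^i}=x^{D^i}$. So \eqref{eq:frob} gives
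\begin{equation}\label{eq:phi1}
\Phi(f)(x)=\overline{f(x)}\qquad\text{for all }x\in E .
\end{equation}

\subsection{Solving the Equation at a Nonsingular Point}

\begin{lemma}\label{lem:mahler}
Let $k\le m$, $Q\in\F[X,Y]$, $x\in E$ and $y\in\F$. Suppose that the numbers
$a_i=(\partial Q/\partial Y_i)(x,\bar y)$ are not all zero. Then at most
$p^{r-1}$ polynomials $f$ of degree less than $k$ satisfy $f(x)=y$ and
$Q(X,\Phi(f))=0$. They can be listed in time $p^{r-1}$ times a polynomial in
$m$, $r$ and the size of the dense representation of $Q$.
\end{lemma}

\begin{proof}
Substitute $X=x(1+T)$ and write $f=\sum_{j<k}c_j(X/x-1)^j$, so that $c_0=y$.
Since $x^{p^i}=x^{D^i}$, we have
\[
\Phi(f)_i=\sum_{j<k}c_j^{p^i}\big((1+T)^{D^i}-1\big)^j .
\]
The $j$-th summand equals $D^{ij}c_j^{p^i}T^j$ modulo $T^{j+1}$. Let $f_{<j}$ be
the part of $f$ formed by $c_0,\dots,c_{j-1}$. For $j\ge1$, Taylor's formula
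gives
\[
Q(X,\Phi(f))\equiv Q(X,\Phi(f_{<j}))+T^jL_j(c_j)\pmod{T^{j+1}},
\qquad L_j(z)=\sum_{i<r}a_iD^{ij}z^{p^i}.
\]
Thus, given $c_0,\dots,c_{j-1}$, the admissible values of $c_j$ form either the
empty set or a coset of $K_j=\{z\in\F:L_j(z)=0\}$. This set is found by linear
algebra over $\F_p$. It remains to prove that
\begin{equation}\label{eq:kernels}
\sum_{j=1}^{k-1}\dim_{\F_p}K_j\le r-1,
\end{equation}
since then at most $p^{r-1}$ partial solutions are alive at any stage.

Choose $\omega\ne0$ in the algebraic closure of $\F$ with $\omega^p=D\omega$.
Then $(\omega^j)^{p^i}=D^{ij}\omega^j$. Put $L(Z)=\sum_ia_iZ^{p^i}$. We have
$L(\omega^jz)=\omega^jL_j(z)$, so $\omega^jK_j$ consists of roots of $L$. The
$\F_p$-linear map $Z\mapsto Z^{p^s}$ acts on $\omega^j\F$ as multiplication by
$D^{sj}\in\F_p$. By Lemma~\ref{lem:prime}, these eigenvalues are distinct for
$1\le j<k$. The sum of the spaces $\omega^jK_j$ is therefore direct, and
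Fact~\ref{fact:lin} gives \eqref{eq:kernels}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:roots}}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Let $A=4D^{r-1}k(N/k)^{1/r}$. We may assume that $A\le m$, since otherwise the
list is empty. Put $h=\lfloor(N/k)^{1/r}\rfloor+1\le2(N/k)^{1/r}$. Then
$k\le m$ and $h\le m<p$.

Let $V$ be the space of polynomials in $\F[X,Y]$ of degree less than $k$ in $X$
and less than $h$ in each $Y_i$. For $Q\in V$ and $\deg f<k$,
\begin{equation}\label{eq:deg1}
\deg Q(X,\Phi(f))<k+(h-1)k(1+D+\dots+D^{r-1})\le2khD^{r-1}\le A .
\end{equation}
Since $\dim V=kh^r>N$, we can find a nonzero $Q\in V$ with $Q(x,\bar y)=0$ for
all $(x,y)\in\cP$.

Let $f$ have agreement at least $A$. By \eqref{eq:phi1} and \eqref{eq:deg1},
$Q(X,\Phi(f))=0$. Write $\partial^b$ for the iterated partial derivative in $Y$
with multi-index $b$. Since $h<p$, Taylor's formula gives
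\[
Q(X,\Phi(f)+Y)=\sum_{b\in\{0,\dots,h-1\}^r}
\frac{(\partial^bQ)(X,\Phi(f))}{b!}\,Y^b ,
\]
and the left side is nonzero. Choose $b$ with $|b|$ minimal such that
$(\partial^bQ)(X,\Phi(f))\ne0$. Then $b\ne0$. Choose $i$ with $b_i>0$, lower
$b_i$ by one to obtain $b'$, and let $\tilde Q=\partial^{b'}Q$. Then
\[
\tilde Q(X,\Phi(f))=0
\qquad\text{and}\qquad
\frac{\partial\tilde Q}{\partial Y_i}(X,\Phi(f))\ne0 .
\]
The second polynomial has degree less than $A$ by \eqref{eq:deg1}. Hence it is
nonzero at some $x$ with $(x,f(x))\in\cP$. So Lemma~\ref{lem:mahler}, applied to
$\tilde Q$ and $(x,f(x))$, finds $f$.

The algorithm runs Lemma~\ref{lem:mahler} for every $b'$ and every pair in
$\cP$ that satisfy its hypothesis. There are at most $h^rN\le2^rN^2$ choices,
and $p\le m^C$. The total time is $m^{O(r)}N^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Let $r=\lceil2B/\delta\rceil$, $s=\lceil4r/\delta\rceil$ and
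$D=\lceil(n+1)^{1/s}\rceil$. Then $n\le m\le2^s(n+1)$. Take any $n$ points of
$E$, and let $N=\lfloor n^B\rfloor$. For large $n$,
\[
4D^{r-1}(N/k)^{1/r}\le2^{r+1}(n+1)^{\delta/4}n^{\delta/2}\le n^\delta .
\]
The field has size $n^{O(s)}$ and the running time is $n^{O(r+B)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
Let $D=2$ and $s=\lceil\log(n+1)\rceil$, and take any $n$ points of $E$. Let
$r=\lceil1/\delta\rceil+1$ and $N=n\ell$. The required inequality
$\eps n\ge2^{r+1}k(n\ell/k)^{1/r}$ is equivalent to
$R\le(\eps/2^{r+1})^{r/(r-1)}\ell^{-1/(r-1)}$. It holds whenever
$R\le4^{-(r+1)}\eps^{1+\delta}/\ell^\delta$.
\end{proof}

\section{A Quadratic Evaluation Set and an Intermediate Result}\label{sec:quad}

In this section and the next, $q$ is any prime power, $s=10r^3$ and
$\F=\F_{q^s}$.

\subsection{The Code}

For $\theta\in\F\setminus\F_q$, let
\[
E_\theta=\{u+\theta/u:u\in\F_q^*\}.
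\]
If distinct $u,u'$ gave the same point, we would have $\theta=uu'\in\F_q$. So
$|E_\theta|=q-1$. For $f\in\F[X]$ we now define
\[
\Phi(f)=\big(f^{\sigma^i}(U+\theta^{q^i}/U)\big)_{0\le i<r}\in\F[U,U^{-1}]^r .
\]
The map $\Phi$ is $\F_q$-linear. If $\deg f<k$, then all exponents of $U$ in
$\Phi(f)$ lie between $-(k-1)$ and $k-1$. By \eqref{eq:frob},
\begin{equation}\label{eq:phi2}
\Phi(f)(u)=\overline{f(u+\theta/u)}\qquad\text{for all }u\in\F_q^* .
\end{equation}
To each pair $(u+\theta/u,y)\in\cP$ we associate the \emph{lifted point}
$(u,\bar y)\in\F^{r+1}$.

We will expand $\Phi(f)$ at the two \emph{ends} $*\in\{\infty,0\}$. Set
\[
(\pi_\infty,\kappa_\infty)=(1/U,\,1),\qquad(\pi_0,\kappa_0)=(U,\,\theta).
\]
Suppose that $\deg f\le j$, and let $c$ be the coefficient of $X^j$ in $f$.
Then at both ends
\begin{equation}\label{eq:ends}
\pi_*^{\,j}\,\Phi(f)\in\overline{\kappa_*^{\,j}c}+\pi_*\F[\pi_*]^r .
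\end{equation}
This follows from
$U+\theta^{q^i}/U=\pi_\infty^{-1}(1+\theta^{q^i}\pi_\infty^2)
=\pi_0^{-1}(\theta^{q^i}+\pi_0^2)$.

\subsection{Choosing $\theta$}

\begin{definition}
An element $\theta\in\F\setminus\F_q$ is \emph{spreading} if, for any two
$\F_q$-subspaces $W,W'\subseteq\F$ of dimension at most $r$, there are at most
$r^2$ integers $0\le j<q$ with $\theta^jW\cap W'\ne\{0\}$.
\end{definition}

\begin{lemma}\label{lem:spread}
All but at most a $1/q$ fraction of the elements of $\F$ are spreading. One of
them can be found in deterministic time $q^{O(r^4)}$.
\end{lemma}

\begin{proof}
Let $t=r^2+1$, and suppose that $\theta\notin\F_q$ is not spreading. Then there
are subspaces $W,W'$, distinct integers $j_1,\dots,j_t\in[0,q)$, and nonzero
$z_1,\dots,z_t\in W$ with $\theta^{j_i}z_i\in W'$. Choose tuples
$\zeta,\zeta'\in\F^r$ that span $W$ and $W'$. There are $a_i,b_i\in\F_q^r$ with
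\[
a_i\cdot\zeta=z_i\ne0,\qquad
\theta^{j_i}(a_i\cdot\zeta)=b_i\cdot\zeta'\qquad(1\le i\le t).
\]
Call $(j_i,a_i,b_i)_{i\le t}$ a \emph{type} of $\theta$. There are at most
$q^{(2r+1)t}$ types. We will show that each of them belongs to at most $2rq$
elements $\theta$.

Fix a type. Let $\Theta$ be a variable, and let $M(\Theta)$ be the $t\times2r$
matrix with rows $(\Theta^{j_i}a_i,-b_i)$.

We claim that, for some $i$, the vector $(a_i,0)$ lies in the row space of
$M(\Theta)$ over $\F_q(\Theta)$. If not, then none of these $t$ functionals
vanishes on the kernel of $M(\Theta)$. As $\F_q(\Theta)$ is infinite, the kernel
contains a vector $(\xi,\xi')$ with $a_i\cdot\xi\ne0$ for all $i$. Taking orders
of vanishing at $\Theta=0$, we obtain
\[
j_i=\ord(b_i\cdot\xi')-\ord(a_i\cdot\xi).
\]
The functions $a_i\cdot\xi$ lie in an $\F_q$-space of dimension at most $r$.
Functions of distinct orders are linearly independent, so at most $r$ different
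orders occur among them. The same holds for the functions $b_i\cdot\xi'$. Hence
the $j_i$ take at most $r^2$ values, a contradiction. This proves the claim.

Let $\rho\le2r$ be the rank of $M(\Theta)$, and let $\Delta(\Theta)$ be a
nonzero $\rho\times\rho$ minor. Its degree is at most $2rq$. Suppose that
$\theta$ has the given type and $\Delta(\theta)\ne0$. Then $M(\theta)$ has rank
$\rho$. After appending the row $(a_i,0)$ from the claim, all minors of order
$\rho+1$ still vanish identically in $\Theta$. So $(a_i,0)$ lies in the row
space of $M(\theta)$. But $(\zeta,\zeta')$ is in the kernel of $M(\theta)$, and
$a_i\cdot\zeta\ne0$. This contradiction shows that $\theta$ is a root of
$\Delta$.

Since $2r\le q^r$ and $(2r+1)t+r+1\le8r^3$, the number of elements that are not
spreading is at most $q+q^{8r^3}\le q^{s-1}$. Finally, exhaustive search over
the field representation, $\theta$, $\zeta$, $\zeta'$ and $j$ takes time
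$q^{O(rs)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $\theta$ be spreading, and let $K=\lfloor N/(r+1)\rfloor+1$. Since
$(r+1)K>N$, there is a nonzero polynomial
\[
Q=B(U)+\sum_{i<r}B_i(U)Y_i,\qquad\deg B,\ \deg B_i<K,
\]
that vanishes at all lifted points. If $\deg f<k$, the Laurent polynomial
$Q(U,\Phi(f))$ has exponents between $-(k-1)$ and $K+k-2$. Unless it is zero, it
has at most $2k+K-3<2k+N/(r+1)$ nonzero roots. By \eqref{eq:phi2}, every $f$ in
the list therefore satisfies $Q(U,\Phi(f))=0$. This is a system of linear
equations over $\F_q$, and we solve it. If all $B_i$ vanish, it has no solution.

Otherwise, consider the homogeneous system $\sum_iB_i\Phi(f)_i=0$. At each end,
let $a^*\in\F^r\setminus\{0\}$ be the coefficient of the lowest power of $\pi_*$
in the vector $(B_i)_i$. Let $W_*=\{z\in\F:a^*\cdot\bar z=0\}$, which has
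dimension at most $r-1$ by Fact~\ref{fact:lin}. By \eqref{eq:ends}, the leading
coefficient $c$ of a homogeneous solution of degree $j$ satisfies
$c\in W_\infty$ and $\theta^jc\in W_0$. Filtering by degree, we see that the
solution space has dimension at most
\[
\sum_{j<k}\dim_{\F_q}(\theta^jW_\infty\cap W_0)\le r^2(r-1)<r^3 .
\]

Now prune as in \cite{KRSW18}. Let $S$ be the affine space of solutions. While
$|S|>1$, and for at most $r^3$ rounds, pick a uniformly random $(x,y)\in\cP$ and
replace $S$ by $\{g\in S:g(x)=y\}$. If a single polynomial remains, output it.

Suppose that $f$ is in the list and that $f,g\in S$ are distinct. At least
$N/(r+1)$ pairs of $\cP$ agree with $f$ and not with $g$. Choosing such a pair
keeps $f$ and lowers the dimension of $S$. Hence $f$ is output with probability
at least $(r+1)^{-r^3}$. These events are disjoint for different $f$, which
gives the bound on the list size. Repeating the procedure
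$(r+1)^{r^3}\poly(r)$ times finds the whole list with high probability.
\end{proof}

\section{Decoding from $(2+\eps)k$ Agreements: Proof of Theorem~\ref{thm:main}}
\label{sec:main}

\subsection{Overview of the Proof}

The linear decoder needs $r$ to be of order $N/k$. Interpolation with
multiplicities needs only $r=O(\log(N/k)/\eps)$, but it produces an equation of
degree $O(r)$ in $Y$. The main work is to solve that equation.

\begin{proposition}\label{prop:solve}
Let $\theta$ be spreading and $k<q$. Let $Q\in\F[U,Y]$ be nonzero, of degree
less than $q$ in $U$ and of total degree at most $2r$ in $Y$. Then all $f$ of
degree less than $k$ with $Q(U,\Phi(f))=0$ can be listed in deterministic time
$q^{O(r^4)}$.
\end{proposition}

We determine the coefficients of $f$ from the top down, which gives a search
tree. Each node carries two polynomials, one for each end, whose degrees never
increase along a path. We show that the tree hardly branches as long as both
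degrees stay constant.

\subsection{Proof of Proposition~\ref{prop:solve}}

Consider pairs $(g,j)$, where $-1\le j<k$ and $g$ is a linear combination of the
monomials $X^i$ with $j<i<k$. For each end $*$, the polynomial
\[
Q\big(U,\ \Phi(g)+\pi_*^{-j}Y\big)\in\F[\pi_*,\pi_*^{-1}][Y]
\]
is nonzero, as it arises from $Q$ by an invertible change of variables over
$\F(U)$. Multiply it by the power of $\pi_*$ that makes its coefficients
polynomials in $\pi_*$, not all divisible by $\pi_*$. Call the result
$Q^*_{g,j}$, and let $P^*_{g,j}\in\F[Y]$ be its reduction modulo $\pi_*$. Then
$P^*_{g,j}$ is nonzero and has degree at most $2r$.

The \emph{search tree} has root $(0,k-1)$. For $j\ge0$, the children of $(g,j)$
are the pairs $(g+cX^j,\,j-1)$, where $c\in\F$ satisfies
\begin{equation}\label{eq:child}
P^*_{g,j}\big(\overline{\kappa_*^{\,j}c}\big)=0\qquad\text{at both ends.}
\end{equation}

\begin{claim}\label{cl:complete}
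If $\deg f<k$ and $Q(U,\Phi(f))=0$, then $(f,-1)$ is a node of the search tree.
\end{claim}

\begin{proof}
Let $g$ be the part of $f$ of degree greater than $j$, and let $c$ be the
coefficient of $X^j$ in $f$. Then $Y=\pi_*^{\,j}\Phi(f-g)$ is a zero of
$Q^*_{g,j}$. Reducing modulo $\pi_*$ and using \eqref{eq:ends} gives
\eqref{eq:child}. The claim follows by descending induction on $j$.
\end{proof}

The \emph{top form} of a nonzero polynomial is its homogeneous part of highest
degree.

\begin{claim}\label{cl:degree}
Let $(g+cX^j,j-1)$ be a child of $(g,j)$, and fix an end. Let $P$ and $P'$ be
the polynomials of the parent and the child at that end, and let
$v=\overline{\kappa_*^{\,j}c}$. Then $\deg P'\le\deg P$. If equality holds, then
$P$ and $P'$ have the same top form $G$, and $P(Y)=G(Y-v)$.
\end{claim}

\begin{proof}
Write $\pi=\pi_*$ and $d=\deg P$. By \eqref{eq:ends}, we have
$\Phi(cX^j)=\pi^{-j}(v+\pi w)$ for some $w\in\F[\pi]^r$. Expand
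\[
Q^*_{g,j}(v+\pi w+Z)=\sum_a\alpha_a(\pi)Z^a,\qquad\alpha_a\in\F[\pi].
\]
Then $P(v+Z)=\sum_a\alpha_a(0)Z^a$. Let $\mu\le d$ be the least $|a|$ with
$\alpha_a(0)\ne0$.

Up to a power of $\pi$, the child's polynomial $Q^*_{g+cX^j,j-1}$ is obtained by
setting $Z=\pi Y$. It therefore equals
\[
\pi^{-\nu}\sum_a\alpha_a(\pi)\pi^{|a|}Y^a,
\qquad\text{where }\ \nu=\min_a\big(\ord_\pi\alpha_a+|a|\big)\le\mu .
\]
Every monomial $Y^a$ that survives reduction modulo $\pi$ has $|a|\le\nu$. Hence
$\deg P'\le\nu\le\mu\le d$.

If $\deg P'=d$, then $\nu=\mu=d$. From $\mu=d$ we see that $P(v+Z)$ is
homogeneous of degree $d$, so it equals the top form $G(Z)$ of $P$. From
$\nu=d$ we see that the top form of $P'$ is
$\sum_{|a|=d}\alpha_a(0)Y^a=G(Y)$.
\end{proof}

\begin{claim}\label{cl:cone}
Let $G\in\F[Y]$ be a nonzero homogeneous polynomial of positive degree. Then
\[
W(G)=\{z\in\F:G(Y+\bar z)=G(Y)\text{ as polynomials}\}
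\]
is an $\F_q$-subspace of dimension at most $r-1$.
\end{claim}

\begin{proof}
Let $V$ be the set of vectors $v$ over the algebraic closure of $\F$ such that
$G(Y+v)=G(Y)$. It is closed under addition. Since $G$ is homogeneous, it is also
closed under multiplication by scalars. It is not the whole space, because $G$
is not constant. Hence $V\cap\F^r$ is a proper $\F$-subspace of $\F^r$, and lies
in a hyperplane defined over $\F$. Now apply Fact~\ref{fact:lin}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:solve}]
Call an edge of the search tree \emph{flat} if the degrees at both ends are the
same for the parent and the child. Deleting all other edges splits the tree into
\emph{flat components}.

Consider a flat component with more than one node. By Claim~\ref{cl:degree}, all
its nodes have the same top forms $G_\infty$ and $G_0$. These have positive
degree, because \eqref{eq:child} has a solution. Suppose that a node $(g,j)$ has
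two flat children, given by $c$ and $c'$. At each end, Claim~\ref{cl:degree}
gives
\[
G_*\big(Y-\overline{\kappa_*^{\,j}c}\big)=P^*_{g,j}(Y)
=G_*\big(Y-\overline{\kappa_*^{\,j}c'}\big).
\]
Therefore $c-c'\in W(G_\infty)$ and $\theta^j(c-c')\in W(G_0)$.

By Claim~\ref{cl:cone}, each node has at most $q^{r-1}$ flat children. Since
$\theta$ is spreading, a node has at most one flat child unless $j$ is one of at
most $r^2$ values, and these values depend only on the component. Every level of
the component thus has at most $q^{r^3}$ nodes. There are at most $k+1\le q$
levels, so the component has at most $q^{r^3+1}$ nodes.

Each node has at most $q^s$ children. So at most $q^{r^3+1+s}$ components hang
directly below any given one. Along an edge that is not flat, the sum of the two
degrees drops by at least one, and this sum starts at no more than $4r$. The
components therefore form a tree of depth at most $4r$, and the search tree has
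at most
\[
(4r+1)\,q^{(r^3+1+s)(4r+1)}=q^{O(r^4)}
\]
nodes. At each node we compute the two polynomials in time $q^{O(r)}$, and find
the children by trying all $c\in\F$. By Claim~\ref{cl:complete}, every solution
appears at the bottom level, where we test it directly.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Find a spreading $\theta$ by Lemma~\ref{lem:spread}, and let $E=E_\theta$. Put
$e=\lceil2\log\lambda\rceil$ and $H=r+e$. Since $r\ge3e/\eps$, we have $H\le2r$
and $2H+1\le(2+\eps)r$.

We look for a nonzero $Q\in\F[U,Y]$, of degree less than $k$ in $U$ and of total
degree at most $H$ in $Y$, that has multiplicity at least $r$ at every lifted
point. The number of unknowns is $k\binom{2r+e}{r}$. By Fact~\ref{fact:interp},
the number of conditions is at most
$\lambda k\binom{2r}{r+1}<\lambda k\binom{2r}{r}$. Moreover,
\[
\binom{2r+e}{r}\Big/\binom{2r}{r}
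=\prod_{i=1}^r\frac{r+e+i}{r+i}
\ge\Big(1+\frac e{2r}\Big)^r\ge2^{e/2}\ge\lambda ,
\]
where we used $1+z\ge2^z$ for $z\in[0,1]$. So $Q$ exists, and linear algebra
finds it in time $q^{O(r)}$.

Let $f$ have degree less than $k$ and agreement at least $(2+\eps)k$. The
Laurent polynomial $Q(U,\Phi(f))$ has exponents between $-(k-1)H$ and
$(k-1)(H+1)$. If it is nonzero, then it has at most
$(k-1)(2H+1)<(2+\eps)kr$ nonzero roots, counted with multiplicity. By
\eqref{eq:phi2} and Fact~\ref{fact:interp}, each agreement gives a root of
multiplicity at least $r$. Hence $Q(U,\Phi(f))=0$, and
Proposition~\ref{prop:solve} finds $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:const}]
Let $q$ be a power of two with $n<q\le2n$. Let
$k=\lfloor\eps n/3\rfloor\ge\eps n/6$ and $\lambda=6\ell/\eps$, so that
$n\ell\le\lambda k$. Apply Theorem~\ref{thm:main} with its accuracy parameter
equal to $1$, and keep any $n$ points of $E$. Agreement $\eps n$ is at least
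$3k$, and $r=O(\log(2\ell/\eps))$.
\end{proof}

\section{Future Directions and Open Questions}

We have shown that the advantages of Parvaresh--Vardy codes at low rates and for
large input lists are largely available in plain RS codes, once the evaluation
points are chosen to suit the Frobenius map. Several questions remain.

\paragraph{Can the factor of two be removed?}
It comes from the degree of the map $u\mapsto u+\theta/u$. A parametrization of
degree one puts us back in the subfield case, where the equation can have
exponentially many solutions. So a new idea seems necessary to reach agreement
$(1+\eps)k$ in time $n^{\poly(\log(N/k),1/\eps)}$.

\paragraph{Polynomial time and smaller lists.}
Theorem~\ref{thm:roots} runs in polynomial time but loses a factor $(N/k)^\delta$
in the agreement. Theorem~\ref{thm:main} loses a constant factor but runs in
quasi-polynomial time. Can one RS code have both advantages? Does the code of
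Theorem~\ref{thm:roots} have lists of size $\poly(N/k)$?

\paragraph{Prime fields.}
Our method has nothing to work with in a prime field. We do not know whether
every RS code of dimension $n^\gamma$ over a prime field has polynomial-size
lists at agreement $n^{(1+\gamma)/2-\delta}$, for any $\delta>0$.

\end{document}
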